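\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}
\numberwithin{equation}{subsection}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}_p}
\newcommand{\E}{\mathcal E}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{The image of $p$-adic monodromy for GKZ exponential sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The slope filtration of the GKZ hypergeometric $F$-isocrystal gives $p$-adic representations of the fundamental group with ramified coefficients. Fu, Li, Wan and Zhang asked for their images, extending a question of Katz on Kloosterman sums. For every GKZ family and every prime, we prove that the image is open in an algebraic group, which we identify. For Kloosterman sums of any rank we give generators of the image and its dimension. In rank two, the image is as large as possible exactly when $p$ satisfies an analogue of Kummer's regularity condition for the Bessel function. For the universal polynomial of degree $d\geq 11$ in at least two variables and every $p\equiv1\bmod d$, we prove an analogue of Igusa's theorem. The image contains $\SL(h,\Z_p[\zeta_p])$ for every slope except the middle one, and on an explicit initial range of slopes it is the full product of the groups $\GL(h,\Z_p[\zeta_p])$.
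\end{abstract}

\maketitle

\section*{Introduction}

\subsection{The slope representations}
Let $q$ be a power of a prime $p$, and let $A=\{w_1,\ldots,w_N\}\subset\Z^n$ span $\mathbb R^n$. Fix a nontrivial character $\psi$ of $\F_p$ and a character $\chi$ of $(\F_q^*)^n$, and extend them to larger fields by the trace and the norm. Consider the sums
$$S(x)=\sum_{t\in(\F_Q^*)^n}\chi(t)\,\psi\Big(\sum_{j=1}^Nx_jt^{w_j}\Big),\qquad x\in\F_Q^N,\quad \F_Q\supset\F_q.$$
Suppose that $\chi=1$ or that $0$ is interior to the convex hull of $A$. Fu, Li, Wan and Zhang \cite{FLWZ} attach to these sums an overconvergent $F$-isocrystal $\Hyp$ on the nondegenerate locus $U_0\subset\mathbb A^N$. We normalize it so that its Frobenius traces are $(-1)^nS(x)$.

Let $\E$ be $\Hyp$ or an overconvergent subquotient of it, and let $X\subset U_0$ be the open set where its Newton polygon is generic. For each slope $s$, of multiplicity $h_s$, choose a constant $c_s$ with $\ord_qc_s=s$ in the coefficient field $K$, enlarging $K$ if necessary. Divide Frobenius by $c_s$ on the graded piece of slope $s$ of the slope filtration \cite{K1}. The result is a unit root $F$-isocrystal, that is, a representation $H_s$ of $\pi_1(X)$ of dimension $h_s$ over $K$. Let
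$$\Gamma\subset\prod_s\GL(H_s),\qquad\Gamma_s\subset\GL(H_s)$$
be the images of the geometric fundamental group $\pi_1^g(X)$. Unlike the arithmetic images, they do not depend on the $c_s$.

Question 5.2 of \cite{FLWZ} asks for the images of these representations, and attributes the Kloosterman case to Katz. The model is the theorem of Igusa \cite{Ig} and its extension to abelian varieties \cite{Ch}, where the image is $\GL(h,\Z_p)$. For exponential sums the coefficients are ramified. Throughout, we put
$$\pi^{p-1}=-p,\qquad R=\Z_p[\pi]=\Z_p[\zeta_p].$$
If $\chi=1$, $q=p$ and $(p-1)s\in\Z$, we take for $c_s$ a power of a uniformizer of $R$. Then $\Gamma_s\subset\GL(h_s,R)$ in a suitable basis. It is suggested in \cite[\S5]{FLWZ} that ramification makes the index infinite. We shall see that this happens for the classical Kloosterman sums, but that for large families the index is finite and can be $1$.

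\subsection{The Lie algebra of the image}
For an embedding $\tau:K\to\Qb$, let $\E^\tau$ be obtained by applying $\tau$ to the coefficients. Let $G$ be the geometric monodromy group of the overconvergent isocrystal $\bigoplus_\tau\E^\tau$. The stabilizer in $G$ of the slope filtration of a fiber acts on the associated graded space. Let $L$ be its image. If $\E$ is pure, $L$ is the centralizer in $G$ of the Newton cocharacter.

\begin{theorem}\label{open}
Regard $\bigoplus_sH_s$ as a vector space over $\Q_p$, and let $\mathbf L$ be the Zariski closure of $\Gamma$. Then $\mathbf L$ is a $\Q_p$-form of $L$, and $\Gamma$ is open in $\mathbf L(\Q_p)$. In particular, $\dim\Gamma=\dim L$.
\end{theorem}

\begin{theorem}\label{large}
Let $q=p$ be odd and $\chi=1$. Suppose $A$ contains a translate of $\{w\in\Z_{\geq0}^n:\sum w_i\leq3\}$. Let $\E$ be the part of weight $n$ of $\Hyp$, and suppose it has at least three distinct generic slopes. Then
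$$\dim\Gamma=\frac{p-1}{2}\Big(\sum_sh_s^2-1\Big).$$
If $s\neq n/2$ and $(p-1)s\in\Z$, then $\Gamma_s$ has finite index in $\GL(h_s,R)$.
\end{theorem}

Our main results concern the image itself, for two basic families.

\subsection{Kloosterman sums}
Let $r=n+1$, and consider the sums attached to $t_1+\cdots+t_n+x/(t_1\cdots t_n)$ over $\mathbb G_{m,\F_p}$. Their slopes are $0,1,\ldots,n$, so the $H_s$ are characters $\rho_0,\ldots,\rho_n$. The product of these characters is geometrically trivial. Put $\theta=z\frac{d}{dz}$, and define $y_i$ and $W_k$ by
$$\sum_{i\geq0}y_i\varepsilon^i=\sum_{j\geq0}\frac{z^{j+\varepsilon}}{\big((1+\varepsilon)\cdots(j+\varepsilon)\big)^r},\qquad W_k=\det(\theta^iy_j)_{0\leq i,j<k}\in1+z\Q[[z]].$$
Thus $W_1=\sum z^j/j!^r$. Write
$$\log W_k=\sum_{m\geq1}\ell_{k,m}z^m,\qquad b_m=m\ell_{1,m},\qquad J=\frac{p-1}{\gcd(r,p-1)}.$$

\begin{theorem}\label{kloosterman}
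Let $p$ be any prime and $r\geq2$.

(i) The $\rho_i$ map $\pi_1^g$ into $1+\pi^2R$. The map $(\log(\rho_0\cdots\rho_{k-1}))_{1\leq k\leq n}$ identifies $\Gamma$ with the $\Z_p$-span of the vectors
$$\lim_{i\to\infty}\pi^{rmp^i}\big(\ell_{1,mp^i},\ldots,\ell_{n,mp^i}\big)\in R^n\qquad(m\geq1,\ p\nmid m).$$

(ii) The rank of $\Gamma$ over $\Z_p$ is $J\lfloor r/2\rfloor$, except for $(p,r)=(2,7)$, where it is $2$.

(iii) There are integers $\epsilon_j\geq0$ such that
$$\log\Gamma_0=\bigoplus_{j=1}^Jp^{\epsilon_j}\pi^{rj}\Z_p.$$
We have $\epsilon_j=0$ if and only if $\ord_pb_j=0$. If $\ord_pb_j=1$, then $\epsilon_j=1$.
\end{theorem}

Take $r=2$ and $p$ odd. The Bessel equation gives $b_1=1$ and $mb_m=-\sum_{0<i<m}b_ib_{m-i}$ for $m\geq2$, so the sequence $b_m$ begins
$$1,\quad-\frac12,\quad\frac13,\quad-\frac{11}{48},\quad\frac{19}{120},\quad-\frac{11\cdot43}{4320}.$$
The group $\Gamma_0$ consists of all the principal units of $\Z_p[\zeta_p+\zeta_p^{-1}]$ if and only if $p$ divides none of $b_1,\ldots,b_{(p-1)/2}$. This holds for $p=3,5,7$ and fails for $p=11,19,43$. For $p=11$ the index is $11$.

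\subsection{The universal polynomial}
Write $|w|=\sum w_i$ for $w\in\Z_{\geq0}^n$. Take $A=\{w\in\Z_{\geq0}^n:|w|\leq d\}$, $\chi=1$ and $q=p\equiv1\bmod d$. The part $\E$ of weight $n$ of $\Hyp$ has rank $(d-1)^n$. Its trace at a polynomial $f$ is Deligne's sum $(-1)^n\sum_{t\in\F_Q^n}\psi(f(t))$ \cite{De}. By \cite{Sp2,AS}, its generic slopes are the numbers $k/d$ with $n\leq k\leq n(d-1)$, with multiplicities
$$h_k=\#\{u\in\{1,\ldots,d-1\}^n:|u|=k\}.$$
For this family we write $H_k$ and $\Gamma_k$ for the objects of slope $k/d$.

\begin{theorem}\label{igusa}
Let $n\geq2$, $d\geq11$ and $p\equiv1\bmod d$. Choose bases of $\Gamma$-stable lattices in the $H_k$.

(i) For every $k\neq nd/2$, the group $\Gamma_k$ contains $\SL(h_k,R)$ and has finite index in $\GL(h_k,R)$.

(ii) The homomorphism
$$\pi_1^g(X)\longrightarrow\prod_{n\leq k\leq n-2+d/2}\GL(h_k,R)$$
is surjective.
\end{theorem}

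In (i), $\SL$ cannot always be replaced by $\GL$. For $n=2$, Proposition \ref{hasse} shows that $\det H_{d-1}$ modulo $\pi$ has geometric order dividing $2d$. We do not compute the index outside the range of (ii), and for the middle slope we determine only the Lie algebra.

\subsection{Earlier work}
The description of the Zariski closure in Theorem \ref{open} comes from D'Addezio's proof \cite{DA2} of Crew's parabolicity conjecture. What has to be added is openness in the central directions, which is the whole problem when the $H_s$ have rank one. For this we adapt Serre's use of transcendence for abelian $\ell$-adic representations \cite{Se}. The computation of $G$ in Theorem \ref{large} is the moment method of Larsen and Katz \cite{K3}. The local ramification of unit root characters was studied by Kramer-Miller \cite{KM}.

Analytic formulas for the Kloosterman eigenvalues go back to Dwork \cite{Dw} and Sperber \cite{Sp1}. Adolphson, Sperber and Zhang \cite{ASZ} recently gave formulas for all of them when $p>r$. Proposition \ref{formula} is a formula of this kind for all $p$.

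In the proof of Theorem \ref{igusa}, the use of the zeros of Hasse invariants follows Igusa. The passage from two variables to $n$ was suggested by the generation of symmetric unitary groups by operators on two tensor factors \cite{Ma}.

\medskip
Section 1 contains the proofs of Theorems \ref{open} and \ref{large}, and Section 2 that of Theorem \ref{kloosterman}. In Section 3 we extract congruences for the $H_k$ from Dwork's matrix. We use them in Section 4 to treat two variables, and we prove Theorem \ref{igusa} in Section 5. Section 6 lists what remains open.

\section{The Lie algebra}

\subsection{The Zariski closure}\label{closure}
We use the following facts about overconvergent $F$-isocrystals on smooth varieties over finite fields \cite{AC,DA1,Ke2}. A mixed object has a weight filtration, and Deligne's bounds on weights of cohomology hold. A pure object is geometrically semisimple, and the identity component of its geometric monodromy group is semisimple.

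By \cite[Theorem 1.1.1]{DA2}, if an overconvergent $F$-isocrystal has constant slopes, then the monodromy group of the underlying convergent isocrystal is the stabilizer of the slope filtration in the overconvergent monodromy group. Hence $L$ is the monodromy group of the graded isocrystal of $\bigoplus_\tau\E^\tau$. The monodromy group of a unit root object is the Zariski closure of the image of $\pi_1^g$ \cite[Proposition 3.7]{Cr}. Let $V$ be $\bigoplus_sH_s$, regarded over $\Q_p$. Since $V\otimes\Qb=\bigoplus_{\tau,s}H_s^\tau$, we get $\mathbf L_{\Qb}\cong L$.

If $\E$ is a direct sum of pure objects, then $G$ is reductive. It is normalized by Frobenius and hence by the Newton cocharacter, whose centralizer $L$ is also reductive. In particular, for any pure object with constant slopes, the $H_s$ are semisimple representations of $\pi_1^g$.

\begin{lemma}\label{pure}
If $\E$ is a direct sum of pure subquotients of $\Hyp$, then $\Lie\Gamma=\Lie\mathbf L$.
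\end{lemma}

\begin{proof}
We may take $c_s=q^s$, and replace $V$ by its semisimplification under $\pi_1(X)$. After a finite \'etale cover and an extension of $\F_q$, we may assume that $X$ has a rational point $x_0$, and that the Zariski closures $\mathbf L\subset\mathbf A$ of $\pi_1^g(X)$ and $\pi_1(X)$ are connected. Both are reductive, and $\mathbf L$ is normal in $\mathbf A$. Choose characters $\mu_1,\ldots,\mu_a$ of $\mathbf A_{\Qb}$ whose restrictions form a $\Q$-basis of the characters of $\mathbf L_{\Qb}$. By Chevalley's theorem \cite[7.9]{Bo}, $\Lie\Gamma$ contains the derived algebra of $\Lie\mathbf L$. So it is enough to prove that the functions $\log\mu_i$ on $\Gamma$ are linearly independent over $\Qb$.

For a closed point $x$, put $\gamma_x=\Frob_x\Frob_{x_0}^{-\deg x}\in\pi_1^g(X)$. Let $\mu=\prod\mu_i^{m_i}$ with $0\neq m\in\Z^a$. Then $\mu(\Frob_x)$ is a monomial with fixed exponents in the suitably ordered eigenvalues of $\Frob_x$ on $V$. By \cite{De} it is therefore an algebraic number, a unit outside $p$, and its complex absolute values are all equal. Its valuations at the places above $p$, divided by $\deg x$, lie in a finite set independent of $x$. Indeed, the conjugates of the sums $S(x)$ over $\Q$ come from finitely many GKZ isocrystals, and each of these has finitely many Newton polygons.

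We claim that the numbers $\log\mu(\gamma_x)$ span an infinite dimensional space over $\Q$. Otherwise one number field contains a power of every $\mu(\Frob_x)$. By the product formula and Kronecker's theorem, these numbers are determined up to roots of unity by their valuations at the finitely many places of that field above $p$. So $\log\mu(\Frob_x)/\deg x$ takes finitely many values $c$. By the Chebotarev theorem, the image of
$$(\log\mu,\deg):\pi_1(X)\to\Qb\times\Z_p$$
lies in the union of the lines $\Z_p\cdot(c,1)$. Hence $\log\mu=0$ on $\Gamma$. This is impossible, as $\mu$ is nontrivial on the connected group $\mathbf L$.

Let $\mathcal A$ be the $\Q$-span of the linear maps $\Q^a\to\Qb$ given by $m\mapsto\sum m_i\log\mu_i(\gamma_x)$. Let $U\subset\Qb$ be a $\Q$-subspace of finite dimension. Choose $\phi\in\mathcal A$ of maximal rank as a map to $\Qb/U$. Maximality implies that every element of $\mathcal A$ sends the kernel of this map into its image. By the claim, the kernel is zero. Applying this repeatedly, we find for every $b$ elements $\gamma_1,\ldots,\gamma_b$ of the group generated by the $\gamma_x$ such that the $ab$ numbers $\log\mu_i(\gamma_j)$ are linearly independent over $\Q$.

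By the $p$-adic theorem of Waldschmidt and Masser \cite{Wa,Das}, an $a\times b$ matrix whose entries are $\Q$-linearly independent logarithms of algebraic numbers has rank at least $ab/(a+b)$. For $b>a(a-1)$, our matrix therefore has rank $a$.
\end{proof}

\subsection{Proof of Theorem \ref{open}}
After a finite cover we may assume that $\mathbf L$ is connected. Its abelianization is the product of a torus and a vector group, with Lie algebras $\mathfrak t$ and $\mathfrak a$. By Chevalley's theorem, it suffices to show that $\Lie\Gamma$ maps onto $\mathfrak t\oplus\mathfrak a$.

By \ref{closure}, the unipotent radical of $\mathbf L$ is the kernel of its action on the graded space for the weight filtration. The Lie algebra of this radical preserves each $H_s$, lowers weights, and maps onto $\mathfrak a$. So conjugation by a Frobenius element has no eigenvalue on $\mathfrak a$ that is a root of unity. On $\mathfrak t$ it has finite order, since the identity component of the arithmetic Zariski closure acts trivially on the torus. Thus the image of $\Lie\Gamma$ has the form $\mathfrak t'\oplus\mathfrak a'$. Lemma \ref{pure} gives $\mathfrak t'=\mathfrak t$. Every subspace of $\mathfrak a$ is algebraic, so Zariski density gives $\mathfrak a'=\mathfrak a$. \qed

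\subsection{Proof of Theorem \ref{large}}
For $a\in\F_p^*$, let $S_a$ and $\E_a$ be the conjugates of $S$ and $\E$ attached to $\psi(a\,\cdot)$. Any four distinct points of the torus impose independent conditions on polynomials of degree at most $3$. By orthogonality,
$$Q^{-N}\sum_{x\in\F_Q^N}|S_a(x)|^2|S_b(x)|^2$$
is therefore the number of quadruples of points of $(\F_Q^*)^n$ such that the formal sum $a[t_1]-a[t_2]+b[t_3]-b[t_4]$ vanishes modulo $p$. This number is at most $2Q^{2n}$ if $a=b$, and at most $Q^{2n}$ if $a\neq\pm b$.

On $U_0$, the trace of $\E_a$ is $(-1)^nS_a+O(Q^{(n-1)/2})$. The terms outside $U_0$ are nonnegative. Hence the trace formula and the weight bounds give
$$\dim\mathrm{Hom}_G(\mathrm{End}\,\E_a,\mathrm{End}\,\E_b)\leq\begin{cases}2&\text{if }a=b,\\1&\text{if }a\neq\pm b.\end{cases}$$
So the $G$-modules $\mathfrak{sl}(\E_a)$, for $a\in\F_p^*/\pm1$, are irreducible and pairwise nonisomorphic, and each $\E_a$ is irreducible.

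If $G$ had finite image on $\E_a$, a power of Frobenius would be scalar, and there would be only one slope. So the semisimple algebra $\Lie G$ maps onto each $\mathfrak{sl}(\E_a)$, with distinct kernels. Since $\E_{-a}\cong\E_a^\vee(-n)$, we get $G^0=\prod_{a\in\F_p^*/\pm1}\SL(\E_a)$. Thus $L^0$ is a product of $(p-1)/2$ copies of the subgroup of determinant one in $\prod_s\GL(h_s)$. This gives the dimension.

The piece of slope $s$ of $\E_{-a}$ is dual to the piece of slope $n-s$ of $\E_a$. If $s\neq n-s$, a third slope absorbs the condition on the determinant. So $L^0$ maps onto the product of the general linear groups of all $p-1$ conjugates of $H_s$. By Theorem \ref{open}, $\Gamma_s$ is open in $\GL(h_s,\Q_p(\zeta_p))$. \qed

\section{The Kloosterman characters}

Let $\Z_q$ be the ring of Witt vectors of $\F_q$, with Frobenius $\sigma$. We write $\hat a$ for the Teichm\"uller lift of $a$. The following lemma is a form of Artin--Schreier--Witt theory; compare \cite{KW}.

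\begin{lemma}\label{asw}
Let $V$ be a finite dimensional $\Q_p$-space, and let $g=\sum g_my^m$ be a series in several variables whose coefficients lie in $\Z_q\otimes V$ and tend to $0$. Let $\xi$ be a continuous homomorphism to $V$ from the fundamental group of the affine $y$-space over $\F_q$. Suppose $\xi(\Frob_a)=\Tr g(\hat a)$ for all points $a$, where $\Tr$ is the absolute trace. For $m$ not divisible by $p$, put
$$\lambda_m=\sum_{i\geq0}\sigma^{-i}(g_{p^im}).$$
Then $\xi(\Frob_a)=\Tr(g_0+\sum\lambda_m\hat a^m)$, and $\xi(\pi_1^g)$ is the smallest $\Z_p$-submodule $\Lambda\subset V$ such that $\Z_q\otimes\Lambda$ contains all the $\lambda_m$.
\end{lemma}

\begin{proof}
The formula follows from $\Tr\circ\sigma=\Tr$. After a constant twist, we may assume $g_0=0$. Let $\mu:V\to\Q_p$ be linear. If all $\mu(\lambda_m)$ vanish, then $\mu\xi=0$ by the Chebotarev theorem. Otherwise scale $\mu$ so that $\min\ord_p\mu(\lambda_m)=0$. Then $\mu\xi$ has values in $\Z_p$, and modulo $p$ it is the Artin--Schreier character of $\sum\mu(\lambda_m)y^m$. This polynomial is nonzero and contains no monomial that is a $p$-th power. So its character is geometrically nontrivial, and $\mu\xi(\pi_1^g)=\Z_p$. The compact modules $\xi(\pi_1^g)$ and $\Lambda$ thus have the same image under every linear form, and hence are equal.
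\end{proof}

\begin{proposition}\label{formula}
For $1\leq k\leq n$, the series $\alpha_k=W_k(\pi^rx)/W_k(\pi^rx^p)$ lies in $1+\pi^2xR\langle x\rangle$. Up to a constant twist, $\rho_0\cdots\rho_{k-1}$ is the character of $\pi_1(\mathbb A^1)$ whose value at a point $a$ of degree $m$ is $\prod_{i<m}\alpha_k(\hat a^{p^i})$.
\end{proposition}

\begin{proof}
Let $K=\Q_p(\pi)$. The Kloosterman isocrystal is the free module with basis $v_0,\ldots,v_n$ on which $x\frac d{dx}$ acts by
$$\nabla v_i=v_{i+1}\quad(i<n),\qquad\nabla v_n=(-\pi)^rxv_0.$$
Its Frobenius $\varphi$, relative to $x\mapsto x^p$, has a matrix invertible over $K\langle x\rangle$. Its slopes are $0,\ldots,n$ at every point of $\mathbb G_m$. These facts are due to Dwork and Sperber; see \cite{XZ} for all $p$ and $r$.

At $x=0$, the relation $\nabla\varphi=p\varphi\nabla$ shows that $\varphi$ is triangular, with diagonal entries $c,pc,\ldots,p^nc$ on $v_n,\ldots,v_0$. Its determinant has constant absolute value on the disc, so $c$ is a unit.

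Let $M$ be the $k$-th exterior power over $K\langle x\rangle$, with $\varphi$ divided by $p^{k(k-1)/2}$. At each point of $\mathbb A^1$ its least slope is $0$, with multiplicity one. So the iterates of $\varphi$ are bounded for the Gauss norm, and
$$M_0=\{v\in M:\|\varphi^jv\|\leq1\text{ for all }j\geq0\}$$
is a $\varphi$-stable $R\langle x\rangle$-lattice. It is free, because $M_0/\pi M_0$ is torsion free over $\F_p[x]$. A high power of $\varphi$ has rank one modulo $\pi$ at every point, so its image generates a direct summand of $M_0/\pi M_0$. Successive approximation lifts this summand to a $\varphi$-stable one. We obtain a nowhere vanishing $v\in M$ with $\varphi v=\alpha v$ and $\alpha\in R\langle x\rangle^*$. Put
$$g=\prod_{i\geq0}\alpha(x^{p^i})/\alpha(0)\in1+\pi xR[[x]].$$
Then $\varphi(gv)=\alpha(0)gv$.

The horizontal sections of the original module are $\sum_i(-\theta)^iy\cdot v_{n-i}$, where $\theta^ry=zy$ and $z=\pi^rx$. The exterior product of those given by $y_0,\ldots,y_{k-1}$ is a section $v'\in M\otimes K[[x]]$. Its coordinate on $v_{r-k}\wedge\cdots\wedge v_n$ is $\pm W_k(\pi^rx)$, and its other coordinates vanish at $0$. Scale $v$ so that $v(0)=v'(0)$. The section $\varphi v'$ is horizontal, so $\varphi v'=\alpha(0)v'$. A solution of this equation is determined by its value at $0$, since $\varphi$ multiplies orders of vanishing by $p$. Hence $v'=gv$, and $W_k(\pi^rx)/g\in K\langle x\rangle$.

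In the standard basis of $M$, the connection is given by the quantum Monk rule for the Grassmannian $\mathrm{Gr}(k,r)$, up to the sign of the parameter. By the theorem of Marsh and Rietsch \cite[\S4]{MR}, the coordinate of its holomorphic flat section on the top class is the constant term of the exponential of the Eguchi--Hori--Xiong Laurent polynomial. Thus $W_k(\pi^rx)$ is the constant term of $\exp(\pi\mathcal L)$, where $\mathcal L$ is a sum of nonconstant Laurent monomials with coefficients $1$ or $\pm x$. Each term other than $1$ involves at least two of these monomials, and $\pi^j/j!\in\pi R$ for $j\geq1$. So $W_k(\pi^rx)\in1+\pi^2xR[[x]]$.

It follows that $W_k(\pi^rx)/g$ lies in $1+\pi xR\langle x\rangle$. Dividing $v$ by this unit changes $\alpha/\alpha(0)$ into $\alpha_k$.
\end{proof}

\subsection{Proof of Theorem \ref{kloosterman}}
Apply Lemma \ref{asw} to $g=(\log\alpha_k)_k$. The sums defining $\lambda_m$ telescope to the limits in (i). As the logarithm is injective on $1+\pi^2R$, this proves (i).

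From now on, let $\lambda_m$ denote the first coordinate. It lies in $\pi^{rj}\Q_p$, where $1\leq j\leq J$ and $j\equiv m\bmod J$. These $J$ lines are independent, so $\log\Gamma_0$ is the direct sum of its intersections with them.

Put $c(a)=(-p)^{\ord_pa!}/a!$, and let $a=\sum a_ip^i$ be the expansion in base $p$. Then $W_1(\pi^rx)$ is obtained from
$$\mathcal W=\sum_{a\geq0}c(a)^r\prod_iz_i^{a_i}$$
by setting $z_i=\pi^rx^{p^i}$. Wilson's theorem gives $c(a)\equiv\prod1/a_i!\bmod p$. So, if $\widetilde W$ is the truncation of $W_1$ to degrees less than $p$,
\begin{equation}\label{digits}
\log\mathcal W=\sum_i\log\widetilde W(z_i)+p\mathcal R,\qquad\mathcal R\in\Z_p[[z_0,z_1,\ldots]].
\end{equation}
A monomial in the $z_l$ that contributes to $x^{mp^i}$ has degree congruent to $m$ modulo $p-1$, hence degree at least $j$. Thus $p\mathcal R$ contributes an element of $p\pi^{rj}\Z_p$. The first sum contributes through the monomials $z_{i-t}^{mp^t}$, whose coefficients lie in $p^{-t}\Z_p$. For $t\geq1$ these contributions lie in $p^{rm-1}\pi^{rm}\Z_p$. Therefore
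\begin{equation}\label{lambda}
\lambda_j\equiv\pi^{rj}b_j/j,\qquad\lambda_m\equiv0\quad(m>j)\qquad\bmod p\pi^{rj}\Z_p.
\end{equation}
This shows that $\epsilon_j\geq0$, with equality exactly when $b_j$ is a unit.

Suppose $\ord_pb_j=1$. Then $j\geq2$ and $p$ is odd. Apart from $z_i^j$, the monomials contributing to $x^{jp^i}$ have degree at least $j+p-1$. By (\ref{digits}) and the estimate above, their contributions lie in $p^2\pi^{rj}\Z_p$. Put $w=-(p-1)!$. Since $\prod_{0<a<p}(lp+a)\equiv(p-1)!\bmod p^2$ for all $l$, we have $c(pa)\equiv w^{-a}c(a)\bmod p^2$. So $c(ap^i)\equiv w^{-a}/a!\bmod p^2$ for $a<p$ and $i\geq1$. The coefficient of $z_i^j$ in $\log\mathcal W$ is thus $w^{-rj}b_j/j$ modulo $p^2$, and $\epsilon_j=1$.

It remains to prove (ii) and the finiteness of the $\epsilon_j$. The GKZ isocrystal for $A=\{e_1,\ldots,e_n,-\sum e_i\}$ is the pullback of the Kloosterman isocrystal by the product map, so Theorem \ref{open} applies. As the slopes are distinct, $L^0$ is a maximal torus of $G$. By \cite{K2,XZ}, the monodromy group of one conjugate $\E_a$ is $\mathrm{Sp}(r)$ for $r$ even, and $\SL(r)$ for $pr$ odd. For $p=2$ and $r$ odd it is $\mathrm{SO}(r)$, or $G_2$ if $r=7$. This settles $p=2$.

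Let $p$ be odd. The conjugate $\E_a$ is the pullback of $\E$ by $x\mapsto a^rx$, and $\E_{-a}$ is geometrically dual to $\E_a$. Suppose $\E_a$ and $\E_b$ define the same simple quotient of $\Lie G$. Then $\E_b$ is the tensor product of $\E_{\pm a}$ with an object of rank one, whose geometric monodromy is finite. So the conjugates of $\log\rho_0$ by $\pi\mapsto\hat b\pi$ and by $\pi\mapsto\pm\hat a\pi$ agree on $\pi_1^g$. By (\ref{lambda}), $\log\Gamma_0$ contains $\pi^r$. Hence $b^r=(\pm a)^r$.

It follows that $\Lie G$ is $\mathfrak{sp}(r)^J$ for $r$ even and $\mathfrak{sl}(r)^{J/2}$ for $r$ odd. This gives (ii). The conjugates of $\rho_0$ give one weight of each factor $\mathfrak{sp}(r)$, or two independent weights of each factor $\mathfrak{sl}(r)$. So $\Gamma_0$ has rank $J$, and every $\epsilon_j$ is finite. \qed

\section{Dwork's matrix}

\subsection{}
For the rest of the proofs, $d\geq11$ and $p=1+de$. In this section $n\leq2$, and $f=\sum_{0<|w|\leq d}x_wt^w$ has leading form $f_d$. Let $y$ be the set of variables $x_w$ with $|w|<d$, and give $x_w$ the \emph{weight} $1-|w|/d$. Let $\mathrm{AH}$ be the Artin--Hasse exponential. For $u,v\in\Z_{\geq1}^n$ put
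$$P_{uv}(x)=[t^{pu-v}]\prod_w\mathrm{AH}(x_wt^w)\in\Z_{(p)}[x],$$
where brackets denote a coefficient. For $n\leq k\leq n+d-2$ define
$$\tau_k=\det(P_{uv})_{|u|,|v|\leq k},\qquad M_k=\big([t^{pu-v}]f_d^{ek}\big)_{|u|=|v|=k},\qquad D_k=\det M_k.$$

The monomials of $P_{uv}$ have weight congruent to $(|v|-|u|)/d$ modulo $\Z$. So $\tau_k$ is a sum of components $\tau_{k,\kappa}$ of integral weights $\kappa\geq0$. For the same reason, the matrix defining $\tau_k$ is block diagonal at $y=0$. Its blocks are $M_l/(el)!$, as $\mathrm{AH}$ and $\exp$ agree in degrees less than $p$. Thus $\tau_{k,0}$ is a unit multiple of $D_n\cdots D_k$. Let $c_{k,m}$ be the coefficient of $y^m$ in $\log(\tau_k/\tau_{k,0})$. It is a rational function of $f_d$. Logarithmic differentiation shows that $p^ic_{k,p^im}$ is $p$-integral if $p\nmid m$.

We call $f_d$ \emph{good} if it is nondegenerate and all the $D_k$ are nonzero at $f_d$. Over $\{D_k\neq0\}$, the solutions of
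$$v^{(p)}=M_kv$$
form an $\F_p$-local system $V_k$. Here $v^{(p)}$ is the vector of $p$-th powers of the entries. Let $\varpi\in R$ be the uniformizer with $\sum\varpi^{p^i}/p^i=0$ and $\mathrm{AH}(\varpi)=\psi(1)$.

\begin{lemma}\label{dwork}
Let $n\leq k\leq n+d-2$.

(i) Every $f$ with good leading form lies in $X$. On this locus, $H_k$ modulo $\pi$ and $V_k$ have the same geometric semisimplification.

(ii) Fix a good $f_d$ over a finite field, and restrict $\Delta_k=\prod_{l\leq k}\det H_l$ to the affine $y$-space. Its geometric image lies in $1+\varpi R$. Modulo $\varpi^2$, it is geometrically the Artin--Schreier character of $\tau_{k,1}/\tau_{k,0}$. Lemma \ref{asw} applies to $\log\Delta_k$, and
$$\lambda_m\equiv\varpi^\kappa c_{k,m}\bmod\varpi^{\kappa+1}$$
if $y^m$ has integral weight $\kappa\geq2$ and all its exponents are less than $p$.
\end{lemma}

\begin{proof}
(i) Let $f$ be defined over $\F_Q$, $Q=p^a$, and let $B(x)=(P_{uv}(\varpi x))$. Put $B_Q=B(\hat x^{p^{a-1}})\cdots B(\hat x)$. Dwork's trace formula \cite{AS}, summed over the coordinate tori, gives
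$$\sum_{t\in\F_Q^n}\psi(f(t))=\sum_{I\subset\{1,\ldots,n\}}(Q-1)^{|I|}Q^{n-|I|}\Tr B_Q^I.$$
Here $B^I$ is the matrix for the restriction of $f$ to the variables in $I$. Conjugation by the diagonal matrix $(\varpi^{|u|/d})$ changes $B$ into
\begin{equation}\label{normalized}
\big(\varpi^{e|u|}P_{uv}(\tilde x)\big),\qquad\tilde x_w=\varpi^{1-|w|/d}x_w.
\end{equation}
So the slopes of $B^I_Q$ are at least $|I|/d$. Consequently $\E$ and $B_Q$ have the same eigenvalues of slope less than $1+(n-1)/d$.

Expand $\Tr\bigwedge^jB_Q$ in products of minors of (\ref{normalized}). A minor is divisible by $\varpi^{e\sum|u|}$, the sum being over its rows. This sum is least when the rows consist of all $u$ with $|u|<l$ and some with $|u|=l$, for the appropriate $l$. The matrix $(P_{uv}(\tilde x))_{|u|,|v|\leq k}$ is block diagonal modulo $\varpi^{1/d}$. Hence, if $f_d$ is good, the slope $k/d$ has multiplicity $h_k$. Moreover, the eigenvalues of this slope, divided by $(\varpi^{ek}/(ek)!)^a$, reduce to those of $M_k^{(p^{a-1})}\cdots M_k$. The last matrix gives the action of Frobenius on $V_k$. For $n=2$ the remaining slopes follow by duality. The Chebotarev and Brauer--Nesbitt theorems give (i).

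(ii) Let $f_d$ be defined over $\F_Q$, and lift its coefficients by Teichm\"uller representatives. Let $s_p$ denote the sum of the digits in base $p$. Let $\mathcal S$ consist of the series $\sum a_my^m\in\Z_Q[\varpi^{1/d}]\langle y\rangle$ such that
$$\ord_\varpi a_m\geq\sum_ws_p(m_w)(1-|w|/d).$$
It is a $\varpi$-adically complete ring. It is stable under $\sigma$, which acts on $\Z_Q$ by Frobenius, fixes $\varpi^{1/d}$ and sends $y$ to $y^p$.

Let $o$ be the set of all $u$ with $|u|\leq k$. Let $C$ be the exterior power of (\ref{normalized}) of order $\#o$, divided by $\varpi^{e\sum_{u\in o}|u|}$. Its entries lie in $\mathcal S$, and $C_{oo}=\tau_k(\tilde x)$ is a unit. The rows other than $o$ lie in $\varpi^e\mathcal S$ and tend to zero. So
$$\eta\mapsto\eta^\sigma C/(\eta^\sigma C)_o$$
is a contraction on row vectors over $\mathcal S$ with $\eta_o=1$. Its fixed point satisfies $\eta^\sigma C=\alpha\eta$, where
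$$\alpha=\tau_k(\tilde x)(1+\varpi^e\beta),\qquad\beta\in\mathcal S.$$
The norm of $\alpha$ at a Teichm\"uller point is the unique unit eigenvalue of the corresponding product of conjugates of $C$. It is therefore the value of $\Delta_k$, up to a constant twist. We have $\alpha/\alpha(0)\equiv1+\varpi\tau_{k,1}/\tau_{k,0}$ modulo terms with $\ord_\varpi>1$. This gives the first two assertions.

Now take $g=\log\alpha$. Since $\log(1+\varpi^e\beta)\in\varpi\mathcal S$, this term contributes a multiple of $\varpi^{\kappa+1}$ to each $g_{p^im}$. The term $\log\tau_k(\tilde x)$ contributes $\varpi^{\kappa p^i}c_{k,p^im}$. For $i\geq1$ its order is at least $\kappa p^i-i(p-1)$, which exceeds $\kappa$ because $\kappa\geq2$.
\end{proof}

\section{Two variables}

\subsection{}
Let $n=2$, $2\leq k<d$ and $\nu=ek<p-1$. Until Proposition \ref{det}, we work over $\overline\F_p$ and write a binary form as $f=\sum_{i=0}^dx_it^i$. Then
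$$M_k=([t^{pu-v}]f^\nu)_{1\leq u,v<k}.$$
We identify a column vector with the polynomial $\phi=\sum\phi_vt^{v-1}$, that is, with a binary form of degree $k-2$. In homogeneous terms, the equation of $V_k$ says that the Cartier operator sends $f^\nu\phi\,dt_1dt_2$ to $\phi\,dt_1dt_2$. So the construction is equivariant under $\GL(2)$. The \emph{stable rank} of $M_k$ is the rank of a high iterate of $\phi\mapsto(M_k\phi)^{(1/p)}$.

\begin{lemma}\label{minor}
Let $f=\sum_{i=a}^bx_it^i$ be general. The principal minor of $M_k$ on the set of $u$ with $a\leq du/k\leq b$ is nonzero.
\end{lemma}

\begin{proof}
Give $x_i$ the degree $i^2$, and let $\delta$ be the piecewise linear interpolation of $i\mapsto i^2$. A monomial of the entry $(u,v)$ has degree at least
$$\nu\,\delta\Big(\frac{du}k+\frac{u-v}\nu\Big)\geq\nu\,\delta\Big(\frac{du}k\Big)+\delta_u(u-v),$$
where $\delta_u$ is the right derivative at $du/k$. For $u=v$ the bound is attained, with a nonzero binomial coefficient since $\nu<p$. As $d/k>1$, the $\delta_u$ increase strictly. So $\sum\delta_u(u-s(u))>0$ for every permutation $s\neq1$. The lowest term of the diagonal product cannot cancel.
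\end{proof}

\begin{lemma}\label{ks}
Consider the stratum of squarefree forms or, if $k\leq d/2$, the stratum of forms with one double root and no other multiple root.

(i) The differential of $D_k$ is nonzero at every point of the stratum where $M_k$ has corank one.

(ii) The locus of corank at least two has codimension at least three in the stratum.

(iii) At a general point of each component of $\{D_k=0\}$ in the squarefree stratum, the stable rank is $k-2$.
\end{lemma}

\begin{proof}
We may assume that $f$ is monic of degree $d$. Write $F=f^\nu=\prod_{i=1}^m(t-z_i)^{\nu_i}$, with distinct $z_i$ and $0<\nu_i<p$. Put $g=\prod(t-z_i)$. For a row vector $\eta$, put $\Psi=\sum\eta_ut^{-pu}$. Then $\eta M_k\phi=[t^{-1}]F\Psi\phi$. All expansions below are at infinity.

Suppose $\eta M_k=0$. Then $F\Psi=Y+O(t^{-k})$ for a polynomial $Y$. The operator $gF'/F-g\frac d{dt}$ annihilates $F\Psi$. Let $\omega_\eta$ be the polynomial obtained by applying it to $Y$. Since $\deg F+k=pk$, the operator sends $O(t^{-k})$ into $O(t^{m-k-2})$. So
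$$\deg\omega_\eta\leq m-k-2,\qquad\omega_\eta(z_i)=\nu_ig'(z_i)Y(z_i).$$
If $\omega_\eta=0$, then $(Y/F)'=0$. This forces $F$ to divide $Y$, and so $Y=0$. A nonzero $F\Psi$ has degree at least $p-k$, hence $\eta=0$. Thus $\eta\mapsto\omega_\eta$ is injective.

For every $\phi$ we have
$$\eta\frac{\partial M_k}{\partial z_i}\phi=-\nu_i[t^{-1}]\frac{F\Psi\phi}{t-z_i}=-\frac{(\omega_\eta\phi)(z_i)}{g'(z_i)}.$$
So we can identify tangent vectors $\xi$ to the space of roots with linear forms on polynomials of degree less than $m$, in such a way that
\begin{equation}\label{pairing}
\eta(\partial_\xi M_k)\phi=\xi(\omega_\eta\phi).
\end{equation}
Taking $\phi\in\ker M_k$ proves (i). Tangent vectors to a locus of constant corank annihilate all the products $\omega_\eta\phi$ with $\phi\in\ker M_k$. If the corank is at least two, these products have at least three different degrees. This proves (ii).

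For (iii), let $\eta$ and $\phi$ be local generators of the left and right kernels along the divisor. The stable rank is $k-2$ unless $\eta\phi^{(p)}=0$. Suppose this product vanishes identically. Then $(\partial_\xi\eta)\phi^{(p)}=0$ for every $\xi$ tangent to the divisor, that is, whenever $\xi(\omega_\eta\phi)=0$. By (\ref{pairing}), the rows $(\partial_\xi\eta)M_k=-\eta\,\partial_\xi M_k$ run over all linear forms vanishing on $\phi$. So $\eta$ and the $\partial_\xi\eta$ span all row vectors. This gives $\phi=0$, a contradiction.
\end{proof}

\begin{proposition}\label{hasse}
If $k\leq d/2$, then $D_k$ is irreducible. If $d/2<k<d$, then
$$D_k=\mathrm{disc}^{\,\nu-(p-1)/2}\cdot D_k^*,$$
where $D_k^*$ is squarefree, prime to the discriminant, and of degree $e(d-k)(d-k-1)$. In both cases $M_k$ has stable rank $k-2$ at a general point of every component of $\{D_k=0\}$.
\end{proposition}

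\begin{proof}
Suppose $k\leq d/2$. Let $T$ be the set of forms with a root of multiplicity at least three. Let $T'$ be the closure of the set of forms with two double roots. Both are irreducible of codimension two. Lemma \ref{minor} for the interval $[2,d-2]$ shows that $D_k$ does not vanish on $T'$. In particular, it is prime to the discriminant.

Suppose $D_k=D'D''$ with nonconstant homogeneous factors. The components of $\{D'=D''=0\}$ have codimension at most two, and the differential of $D_k$ vanishes on them. By Lemma \ref{ks} they lie in $T\cup T'$. So $T=\{D'=D''=0\}$. At a form with two triple roots and all other roots simple, $T$ has two formal branches, which meet in codimension two in $T$. But a complete intersection local ring is connected in codimension one \cite{Ha}. This contradiction proves irreducibility.

Now suppose $k>d/2$, so that $2\nu>p-1$. Consider the curve $f=(t^2-\varepsilon)f_1$ with $f_1$ general. It crosses the discriminant transversally at a general point. The entry $(1,1)$ of $M_k$ has order exactly $\nu-(p-1)/2$ in $\varepsilon$, and the other entries of the first row have larger order. By Lemma \ref{minor} for $[2,d]$, the minor on $u,v\geq2$ is nonzero at $\varepsilon=0$. This gives the multiplicity of the discriminant and the stable rank along it. The remaining assertions follow from Lemma \ref{ks} and $\deg D_k=ek(k-1)$.
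\end{proof}

An automorphism $g$ with $g-1$ of rank one is a \emph{transvection} if $\det g=1$, and a \emph{homology} otherwise. By McLaughlin's theorem \cite{Mc}, an irreducible linear group over $\F_p$, $p$ odd, that is generated by transvections is the special linear group or a symplectic group. We also need the following case of the classification of reflection groups.

\begin{lemma}\label{group}
An irreducible primitive subgroup of $\GL(h,\F_p)$, $h\geq2$, which contains a homology of order at least $6$ contains $\SL(h,\F_p)$.
\end{lemma}

\begin{proof}
By Clifford's theorem, every normal subgroup acts isotypically. If it contains a homology or a transvection, it is therefore irreducible. So there are two conjugate homologies of order at least $6$ which do not commute. Write them as
$$g=1+(c-1)v\otimes\alpha,\qquad g'=1+(c-1)v'\otimes\alpha',\qquad\alpha(v)=\alpha'(v')=1.$$
We show that they generate a group containing a transvection. If $v,v'$ or $\alpha,\alpha'$ are proportional, then $g^{-1}g'$ is one. Suppose they are not.

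If $\alpha(v')\alpha'(v)\neq1$, the group acts on the plane $\langle v,v'\rangle$ and fixes a complement. A subgroup of $\mathrm{PGL}(2,\F_p)$ of order prime to $p$ is cyclic, dihedral, $A_4$, $S_4$ or $A_5$. In such a group, elements of order at least $6$ have the same fixed points. Since $g$ and $g'$ do not commute, our group has an element of order $p$, and this is a transvection.

If $\alpha(v')\alpha'(v)=1$, scale $v'$ and $\alpha'$ so that both factors are $1$. Put $z=v'-v$ and $\beta=\alpha'-\alpha$. Then $\alpha(z)=\beta(v)=\beta(z)=0$, and
$$g^{-1}g'=1+(c-1)(z\otimes\alpha+c^{-1}v\otimes\beta+z\otimes\beta).$$
Conjugation by $g$ multiplies $z\otimes\alpha$ by $c^{-1}$ and $v\otimes\beta$ by $c$. As $c\neq c^{-1}$, the commutator of $g^{-1}g'$ with its conjugate is $1$ plus a nonzero multiple of $z\otimes\beta$.

The transvections thus generate an irreducible normal subgroup. No homology normalizes a symplectic group in dimension greater than two, so McLaughlin's theorem finishes the proof.
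\end{proof}

\begin{proposition}\label{modp}
The local systems $V_2,\ldots,V_d$ are geometrically irreducible. For $3\leq k<d$, the geometric monodromy group of their direct sum contains $\SL(V_k)$, acting trivially on the other summands.
\end{proposition}

\begin{proof}
If $z_1,\ldots,z_d$ are the roots of $f$, then $V_d$ consists of the polynomials $f\sum c_i/(t-z_i)$ with $c_i\in\F_p$ and $\sum c_i=0$. This is the standard representation of the symmetric group, which is irreducible as $p>d$.

Let $k<d$, and let $Z\subset\mathbb P^d$ be the divisor of $D_k$. A sub-local system of $V_k$ spans a subbundle $\mathcal V$ of $\mathcal O^{k-1}$ on $\mathbb P^d-Z$. On a line not contained in $Z$, it extends to a subbundle $\bigoplus\mathcal O(-a_i)$ with $a_i\geq0$. The matrix $M_k$ gives a generic isomorphism
$$\bigoplus\mathcal O(-a_i)\longrightarrow\bigoplus\mathcal O(\nu-pa_i).$$
For $a=\max a_i$, this implies $-a\leq\nu-pa$. As $\nu<p-1$, we get $a=0$. So $\mathcal V$ is a constant subspace of the space of binary forms of degree $k-2$. There are finitely many sub-local systems, so the connected group $\GL(2)$ preserves this subspace. Since $k-2<p$, it is zero or the whole space. Thus $V_k$ is irreducible.

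The equation $v^{(p)}=M_kv$ defines a finite flat group scheme, also along $Z$. At the generic point of a component of $Z$, its connected part has order $p$ by Proposition \ref{hasse}. So inertia acts trivially on the quotient of $V_k$ by a line. The determinant of $V_k$ is the Kummer character of $D_k^{1/(p-1)}$. Hence the image of inertia is generated by transvections and one homology. The homology has order $p-1$ along a reduced component. Along the discriminant, its order is that of $k/d-1/2$ in $\Q/\Z$, which is at least $3$.

An automorphism $g$ with $g-1$ of rank one can move a block of a system of imprimitivity only if $\det g=-1$. So a system of imprimitivity defines a connected cover of $\mathbb P^d-Z$ which is unramified in codimension one on $\mathbb P^d$. By purity, this cover is trivial. Thus $V_k$ is primitive.

If $k\leq d-2$, the divisor $Z$ has a reduced component. If $k=d-1$, the homology along the discriminant has order at least $6$, as $d\geq11$. Lemma \ref{group} shows that the monodromy group of $V_k$ contains $\SL(V_k)$. The simple group $\mathrm{PSL}(k-1,\F_p)$ is not a composition factor for any other summand. It is therefore a composition factor of the kernel of the action on those summands. This kernel is normal, so it contains $\SL(V_k)$.
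\end{proof}

\begin{proposition}\label{det}
Let $n=2$ and $d'=\lfloor d/2\rfloor$. Then $(\det H_2,\ldots,\det H_{d'})$ maps $\pi_1^g(X)$ onto $(R^*)^{d'-1}$.
\end{proposition}

\begin{proof}
It is equivalent to treat $(\Delta_2,\ldots,\Delta_{d'})$. The polynomials $D_2,\ldots,D_{d'}$ are irreducible of distinct degrees. Their Kummer characters are thus independent, and we have surjectivity modulo $\pi$. It remains to show that the affine spaces of Lemma \ref{dwork} (ii) generate $(1+\pi R)^{d'-1}$.

\smallskip
\emph{Claim.} Let $2\leq k\leq d'$ and $1\leq\kappa\leq p$. There is a monomial $y^m$ of weight $\kappa$, with exponents less than $p$, such that $c_{k,m}$ modulo $p$ has a pole along $D_k=0$.
\smallskip

Choose $w$ with $|w|=d$ such that $c=\partial\tau_{k,0}/\partial x_w$ is not divisible by $D_k$ modulo $p$. Write $w=a+b=a'+b'$ in $\Z_{\geq0}^2$, with $|a|=d'-1$ and $|a'|=d'$. The degrees of $a,b,a',b'$ lie between $k-1$ and $d-k+1$. None is congruent modulo $d$ to a difference $|u|-|v|$ with $2\leq|u|,|v|\leq k$. So the first derivatives of these $P_{uv}$ with respect to $x_a,x_b,x_{a'},x_{b'}$ vanish at $y=0$. Also, at $y=0$,
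$$\frac{\partial^2P_{uv}}{\partial x_a\partial x_b}=\frac{\partial^2P_{uv}}{\partial x_{a'}\partial x_{b'}}=\frac{\partial P_{uv}}{\partial x_w}.$$
Thus the coefficient of $x_ax_b$ in $\tau_{k,1}$ is $c$. That of $x_{a'}x_{b'}$ is $c$, or $c/2$ if $a'=b'$. In these variables, $x_ax_b$ is the only monomial of weight one divisible by $x_a$. Take
$$y^m=(x_ax_b)^\kappa\quad(\kappa<p),\qquad y^m=(x_ax_b)^{p-1}x_{a'}x_{b'}\quad(\kappa=p).$$
In both cases the coefficient of $y^m$ in $\tau_{k,1}^\kappa/\kappa$ is a $p$-adic unit times $c^\kappa$. The other terms of weight $\kappa$ in $\log(\tau_k/\tau_{k,0})$ are $p$-integral, with denominator dividing $\tau_{k,0}^{\kappa-1}$. This proves the claim.

For $l<k$, the function $c_{l,m}$ has no pole along $D_k=0$. So for each $\kappa$, the vectors $(c_{k,m})_k$ span $\overline\F_p^{\,d'-1}$, as $f_d$ runs over good forms and $y^m$ over monomials of weight $\kappa$ with exponents less than $p$.

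Reduction modulo $\varpi^2$ and the logarithm identify $1+\varpi R$ with $\F_p\times\varpi^2R$. Let $\mu=(\mu_1,\mu_2)$ be a homomorphism from $\F_p^{d'-1}\times(\varpi^2R)^{d'-1}$ to $\F_p$ which vanishes on the geometric images of all our affine spaces. By Lemmas \ref{asw} and \ref{dwork}, for every good $f_d$,
$$\mu_1\big((\tau_{k,1}/\tau_{k,0})_k\big)+\sum_{p\nmid m}\mu_2(\lambda_m)y^m=0.$$
Here we use that $\tau_{k,1}$ has degree at most $d<p$ in $y$, so that it contains no $p$-th power. The first term has weight one. So $\mu_2(\lambda_m)=0$ if $y^m$ has weight at least two.

Now $\mu_2$ vanishes on multiples of $\varpi^{p+1}$. Suppose it vanishes on multiples of $\varpi^{\kappa+1}$, where $2\leq\kappa\leq p$. The congruence for $\lambda_m$ and the spanning property show that it vanishes on multiples of $\varpi^\kappa$. Hence $\mu_2=0$. The spanning property for $\kappa=1$ then gives $\mu_1=0$. A proper closed subgroup of a pro-$p$ group is annihilated by a nonzero homomorphism to $\F_p$, so the proof is complete.
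\end{proof}

\section{Proof of the analogue of Igusa's theorem}

\subsection{Separated variables}\label{separate}
The exponential sum of a sum of polynomials in disjoint sets of variables is the product of their exponential sums. By the Chebotarev theorem and the semisimplicity in \ref{closure}, the graded representation $\bigoplus H_k$ restricts on such a family to the tensor product of the graded representations of the summands.

Take the base point $\sum t_i^d$. The family $\sum a_it_i^d$ has geometric monodromy $\mu_d^n$, by the evaluation of its sums as Gauss sums. This group has order prime to $p$ and acts with distinct characters. So a stable lattice in $H_k$ has a basis of eigenvectors $e_u$, where $u\in\{1,\ldots,d-1\}^n$ and $|u|=k$. Let $\overline V$ be the reduction of this lattice modulo $\pi$, and let $\overline\Gamma$ be the image of $\Gamma_k$ in $\GL(\overline V)$.

For $i\neq j$, let $G_{ij}\subset\overline\Gamma$ be the monodromy group of the family $g(t_i,t_j)+\sum_{l\neq i,j}t_l^d$, where $g$ is a good binary form. The span of the $e_u$ with prescribed coordinates outside $\{i,j\}$ is stable under $G_{ij}$. We call it an \emph{$(i,j)$-block}, of \emph{level} $u_i+u_j$. By Lemma \ref{dwork} and Proposition \ref{modp}, a block of level $l\leq d$ is isomorphic to $V_l$. A block of level $2d-l$ is dual to $V_l$, because complex conjugation is trivial modulo $\pi$. In particular, all blocks are irreducible.

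\begin{lemma}\label{root}
Let $n\geq3$ and $k\neq nd/2$. Let $u$ and $v$ be indices of the basis such that $v$ is obtained by adding $1$ to $u_i$ and subtracting $1$ from $u_j$. If $u_i+u_j\neq d$, then $\overline\Gamma$ contains the elementary transvection which sends $e_u$ to $e_u+e_v$ and fixes the other basis vectors.
\end{lemma}

\begin{proof}
Let $\mathbb T$ be the product of the diagonal subgroups of $\SL(V_l)$ for $3\leq l<d$. By Proposition \ref{modp}, it maps to each $G_{ij}$. It acts there on $e_u$ by a character $\varepsilon(u_i,u_j)$, which we write additively. We have $\varepsilon(d-a,d-b)=-\varepsilon(a,b)$, and $\varepsilon(a,b)=0$ if $a+b\in\{2,d,2d-2\}$. For $3\leq l<d$, the $\varepsilon(a,b)$ with $a+b=l$ are distinct nontrivial characters of the $l$-th factor. Put
$$\eta_a(c)=\varepsilon(a+1,c)-\varepsilon(a,c).$$

We claim that $c\mapsto\eta_a(c)$ is injective unless $2a+1=d$. The set of factors on which $\eta_a(c)$ is nontrivial determines $a+c$ up to the reflection $l\mapsto2d-1-l$. So if $\eta_a(c)=\eta_a(c')$ with $c<c'$, then $(a+c)+(a+c')=2d-1$. This forces $3\leq a+c<d$. Restriction to the factor $a+c$ gives $\varepsilon(a,c)=\varepsilon(d-a-1,d-c')$, and hence $a=d-a-1$.

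We may take $(i,j)=(1,2)$. Let $l=a+b$ with $3\leq l<d$, and consider the elementary transvection in $\SL(V_l)$ for the move $(a,b)\to(a+1,b-1)$. Its image in $G_{12}$ is $1$ plus a sum, with nonzero coefficients, of the matrix units for the moves
$$(a,b,c)\to(a+1,b-1,c),\qquad(d-a-1,d-b+1,d-c)\to(d-a,d-b,d-c).$$
Here $c=(c_3,\ldots,c_n)$, and $d-c$ is taken coordinatewise. We have $|c|=k-l$ for the first kind of move and $|c|=nd-k-l$ for the second. As $2k\neq nd$, different moves have different $c$.

In both cases, the copies of $\mathbb T$ in $G_{1m}$ and $G_{2m}$, for $m\geq3$, act on the matrix unit by $\eta_a(c_m)$ and $-\eta_{b-1}(c_m)$. Since $a+b\neq d$, one of $\eta_a$ and $\eta_{b-1}$ is injective. So the matrix units have distinct characters under the diagonal subgroup of $\overline\Gamma$. Their pairwise products vanish. Hence their linear combinations $Y$ with $1+Y\in\overline\Gamma$ form a module under this subgroup. The module must contain each matrix unit. These units account for all the moves in the lemma.
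\end{proof}

\begin{proposition}\label{sl}
If $n\geq2$ and $n<k<nd/2$, then $\overline\Gamma$ contains $\SL(\overline V)$.
\end{proposition}

\begin{proof}
For $n=2$ this is Proposition \ref{modp}. Let $n\geq3$, and let $\Sigma$ be the normal subgroup generated by all transvections in $\overline\Gamma$. By Lemma \ref{root}, $\Sigma$ contains the special linear group of every block of level different from $d$. If $k=n+1$, the lemma gives all elementary transvections.

Let $k\geq n+2$. Then there is a $(1,2)$-block $U$ whose level lies between $4$ and $d-1$, namely one of level $\max(4,k-(n-2)(d-1))$. Its dimension is at least three.

A nonzero subspace stable under $\mu_d^n$ and all the $G_{1j}$ equals $\overline V$. Indeed, it is spanned by basis vectors and contains each $(1,j)$-block that it meets, and any two indices are joined by a chain of such blocks. In particular, $\overline V$ is irreducible under $\overline\Gamma$, hence semisimple under $\Sigma$. A transvection in $\SL(U)$ acts nontrivially on some irreducible $\Sigma$-submodule $U'$. Then $U'$ meets $U$ and so contains it.

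An element of $\overline\Gamma$ which stabilizes a nonzero subspace of $U'$ stabilizes $U'$, because $\Sigma$ is normal. This applies to $\mu_d^n$ and $G_{12}$. For each $j\geq3$, there is $e_u\in U$ with $u_1+u_j\neq d$. Its $(1,j)$-block lies in $U'$, so $G_{1j}$ also stabilizes $U'$. Thus $U'=\overline V$, and $\Sigma$ is irreducible.

Since $\dim U\geq3$, the group $\Sigma$ contains two transvections with the same center and different axes. It is therefore not symplectic, and McLaughlin's theorem gives $\Sigma=\SL(\overline V)$.
\end{proof}

\begin{lemma}\label{lift}
Let $p\geq5$ and $h\geq2$. Suppose that a closed subgroup of $\GL(h,R)$ contains $\SL(h,\F_p)$ modulo $\pi$, and contains an element $1+\pi Y$ with $Y$ nonscalar modulo $\pi$. Then it contains $\SL(h,R)$.
\end{lemma}

\begin{proof}
Its closed commutator subgroup lies in $\SL(h,R)$ and maps onto $\SL(h,\F_p)$. The graded pieces of its congruence filtration are submodules of $\mathfrak{sl}(h,\F_p)$. The first contains all $gYg^{-1}-Y$ with $g\in\SL(h,\F_p)$. These are not all scalar, since $\SL(h,\F_p)$ is perfect and $Y$ is nonscalar. So the first piece is $\mathfrak{sl}(h,\F_p)$. This Lie algebra is perfect, and taking commutators shows that all the graded pieces are full.
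\end{proof}

\subsection{Proof of Theorem \ref{igusa}}
(i) The index is finite by Theorem \ref{large}. For the inclusion of $\SL(h_k,R)$, we may assume $n<k<nd/2$ by duality. By Proposition \ref{sl}, we only need an element $1+\pi Y$ as in Lemma \ref{lift}.

Consider the family $t^d+y_1t^2+y_2t^{d-2}$ in one variable, and call its slope characters $\chi_1,\ldots,\chi_{d-1}$. They are geometrically trivial modulo $\pi$. The polynomials $P_{12}$ and $P_{21}$ have no constant or linear term. For $u=1,2$, the polynomial $P_{uu}$ has constant term $1/(eu)!$ and no linear term, and its coefficient of $y_1y_2$ is $1/(eu-1)!$. So the coefficient of $y_1y_2$ is $e$ in $\tau_{1,1}/\tau_{1,0}$ and $3e$ in $\tau_{2,1}/\tau_{2,0}$. By Lemma \ref{dwork} (ii), the character $\chi_2/\chi_1=\Delta_2/\Delta_1^2$ is geometrically nontrivial modulo $\pi^2$.

Put $t=t_1$ and add $t_2^d+\cdots+t_n^d$. By \ref{separate}, the monodromy of the resulting family acts on $e_u$ by $\chi_{u_1}$. Since $n<k<nd/2$, both $u_1=1$ and $u_1=2$ occur in $H_k$. This gives the required element.

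(ii) Let $k\leq n-2+d/2$, and restrict to the family $f(t_1,t_2)+t_3^d+\cdots+t_n^d$. Then $H_k$ becomes a direct sum of representations $H_l$ for two variables, with $l\leq k-n+2$. The one with $l=k-n+2$ occurs exactly once. The determinants for $n$ variables are thus obtained from those for two variables by a unitriangular integer matrix. By Proposition \ref{det}, they are jointly surjective.

In this range the ranks $h_k=\binom{k-1}{n-1}$ are distinct. Fix $k>n$, and consider the kernel of the projection to the other factors. It is a normal subgroup of $\Gamma_k$, and it has $\mathrm{PSL}(h_k,\F_p)$ as a composition factor. So it contains $\SL(h_k,\F_p)$ modulo $\pi$. Its commutators with $\SL(h_k,R)\subset\Gamma_k$ supply an element as in Lemma \ref{lift}. Hence it contains $\SL(h_k,R)$. The image therefore contains $\prod\SL(h_k,R)$, and it is the whole product. \qed

\section{Open questions}

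For the universal polynomial and $k\neq nd/2$, Theorem \ref{igusa} reduces the computation of $\Gamma_k$ to that of an open subgroup of $R^*$. Our proof of Proposition \ref{det} uses a Hasse invariant with a simple zero. For higher slopes, separation of variables produces multiple zeros.

\begin{question}
Let $n\geq3$, $d\geq11$ and $p\equiv1\bmod d$. Is $\det\Gamma_k=R^*$ for every $k\neq nd/2$? What is the exact image for $k=nd/2$?
\end{question}

For classical Kloosterman sums, Theorem \ref{kloosterman} (i) expresses each $\epsilon_j$ as a minimum of valuations, and part (iii) evaluates it when $p^2\nmid b_j$.

\begin{question}
For $r=2$, is $\epsilon_j\leq1$ always? Are there infinitely many primes for which all $\epsilon_j$ vanish, and infinitely many for which they do not?
\end{question}

\begin{thebibliography}{FLWZ}

\bibitem[AC]{AC} T. Abe and D. Caro, \emph{Theory of weights in $p$-adic cohomology}, Amer. J. Math. 140 (2018).

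\bibitem[AS]{AS} A. Adolphson and S. Sperber, \emph{Exponential sums and Newton polyhedra: cohomology and estimates}, Ann. of Math. 130 (1989).

\bibitem[ASZ]{ASZ} A. Adolphson, S. Sperber and H. Zhang, \emph{Maximal unipotent monodromy and $p$-adic eigenvalue formulas}, arXiv:2611.05886.

\bibitem[Bo]{Bo} A. Borel, \emph{Linear Algebraic Groups}, 2nd ed., Springer, 1991.

\bibitem[Ch]{Ch} C.-L. Chai, \emph{Methods for $p$-adic monodromy}, J. Inst. Math. Jussieu 7 (2008).

\bibitem[Cr]{Cr} R. Crew, \emph{$F$-isocrystals and their monodromy groups}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[DA1]{DA1} M. D'Addezio, \emph{The monodromy groups of lisse sheaves and overconvergent $F$-isocrystals}, Selecta Math. 26 (2020).

\bibitem[DA2]{DA2} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. 198 (2023).

\bibitem[Das]{Das} S. Dasgupta, \emph{Ranks of matrices of logarithms of algebraic numbers I: the theorems of Baker and Waldschmidt--Masser}, arXiv:2303.02037.

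\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil I, II}, Publ. Math. IH\'ES 43 (1974) and 52 (1980).

\bibitem[Dw]{Dw} B. Dwork, \emph{Bessel functions as $p$-adic functions of the argument}, Duke Math. J. 41 (1974).

\bibitem[FLWZ]{FLWZ} L. Fu, P. Li, D. Wan and H. Zhang, \emph{$p$-adic GKZ hypergeometric complex}, arXiv preprint, first version 2018.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. 84 (1962).

\bibitem[Ig]{Ig} J. Igusa, \emph{On the algebraic theory of elliptic modular functions}, J. Math. Soc. Japan 20 (1968).

\bibitem[K1]{K1} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque 63 (1979).

\bibitem[K2]{K2} N. Katz, \emph{Gauss Sums, Kloosterman Sums, and Monodromy Groups}, Ann. of Math. Studies 116, 1988.

\bibitem[K3]{K3} N. Katz, \emph{Moments, Monodromy, and Perversity}, Ann. of Math. Studies 159, 2005.

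\bibitem[Ke]{Ke2} K. Kedlaya, \emph{\'Etale and crystalline companions, I}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

\bibitem[KM]{KM} J. Kramer-Miller, \emph{The monodromy of unit-root $F$-isocrystals with geometric origin}, arXiv:1812.02803.

\bibitem[KW]{KW} M. Kosters and D. Wan, \emph{Genus growth in $\Z_p$-towers of function fields}, Proc. Amer. Math. Soc. 146 (2018).

\bibitem[Ma]{Ma} I. Marvian, \emph{Restrictions on realizable unitary operations imposed by symmetry and locality}, Nature Physics 18 (2022).

\bibitem[Mc]{Mc} J. McLaughlin, \emph{Some groups generated by transvections}, Arch. Math. 18 (1967).

\bibitem[MR]{MR} R. J. Marsh and K. Rietsch, \emph{The $B$-model connection and mirror symmetry for Grassmannians}, Adv. Math. 366 (2020).

\bibitem[Se]{Se} J.-P. Serre, \emph{Abelian $\ell$-adic Representations and Elliptic Curves}, Benjamin, 1968.

\bibitem[Sp1]{Sp1} S. Sperber, \emph{Congruence properties of the hyperkloosterman sum}, Compositio Math. 40 (1980).

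\bibitem[Sp2]{Sp2} S. Sperber, \emph{On the $p$-adic theory of exponential sums}, Amer. J. Math. 108 (1986).

\bibitem[Wa]{Wa} M. Waldschmidt, \emph{Transcendance et exponentielles en plusieurs variables}, Invent. Math. 63 (1981).

\bibitem[XZ]{XZ} D. Xu and X. Zhu, \emph{Bessel $F$-isocrystals for reductive groups}, Invent. Math. 227 (2022).

\end{thebibliography}

\end{document}
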